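\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{propos}[thm]{Proposition}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ba}{\mathbf a}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\drift}{drift}

\title{Nonlinear harness processes and their Gaussian fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a nonlinear harness process each height $\eta(i)$, $i\in\Z^d$, is replaced at
rate 1 by a random increasing function of the nearby heights. We assume that the
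rule is smooth and elliptic and that its mean increment is a constant plus a
discrete divergence. The noise only needs a finite variance. There is no small
parameter, no reversibility and no formula for the invariant measures. In every
dimension we show that there is exactly one ergodic invariant measure for each
slope, that the rescaled surface solves a nonlinear parabolic equation, and that
its fluctuations, from any Lipschitz initial profile, converge to the linearized
equation driven by white noise. In particular the stationary process converges to
the Edwards--Wilkinson equation, and the invariant measures scale to the Gaussian
free field.
\end{abstract}

\section{Introduction}

\paragraph*{The nonlinear harness process}
Let $G$ be a probability measure on a space of marks $\eps$ and let
$N\subset\Z^d$ be a finite set containing $0$. A \emph{rule} is a measurable
function $\Phi(\eps,\eta)$ that depends on $\eta\in\R^{\Z^d}$ through
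$(\eta(j))_{j\in N}$. Write $\tau_i\eta=\eta(i+\cdot)$, and let $\eta^{i,\eps}$ be
$\eta$ with the height at $i$ replaced by $\Phi(\eps,\tau_i\eta)$. We study the
process with generator
\[
 f\mapsto\sum_{i\in\Z^d}\int[f(\eta^{i,\eps})-f(\eta)]\,G(d\eps).
\]
On the lattice we put $\nabla_kf(i)=f(i+e_k)-f(i)$,
$\nabla^c_kf(i)=\frac12(f(i+e_k)-f(i-e_k))$ and
$\dv F(i)=\sum_k(F_k(i)-F_k(i-e_k))$. A function of $\eta$ is \emph{local} if it
depends on finitely many differences $\eta(j)-\eta(0)$. The \emph{increment} of
the rule is $J(\eps,\eta)=\Phi(\eps,\eta)-\eta(0)$. We assume throughout:
\begin{itemize}
\item[(A1)] \emph{Averaging.} $\Phi(\eps,\cdot)$ is $C^1$ and nondecreasing,
$\Phi(\eps,\eta+c)=\Phi(\eps,\eta)+c$ for constants $c$, and
$\int\Phi(\eps,0)^2G(d\eps)<\infty$.
\item[(A2)] \emph{Ellipticity.} There are $\delta>0$, a set $S\subset N$ with at
least two points that generates the group $\Z^d$, and a set of \emph{good} marks
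of probability at least $\delta$, such that
$\partial\Phi/\partial\eta(j)\ge\delta$ for all $j\in S$, all $\eta$ and all good
$\eps$.
\item[(A3)] \emph{Conservation in the mean.} There are $v\in\R$, $b\in\R^d$ and a
local, Lipschitz, $C^1$ function $A=(A_1,\dots,A_d)$ such that
\[
 \int J(\eps,\eta)\,G(d\eps)=v+b\cdot\nabla^c\eta(0)
 +\sum_k[A_k(\eta)-A_k(\tau_{-e_k}\eta)].
\]
\end{itemize}

The rule $\Phi=\sum_jp(0,j)\eta(j)+\eps$ gives Hammersley's harness process
\cite{H} in the continuous time version of Hsiao \cite{Hs} and of Ferrari and
Niederhauser \cite{FN}; the matrix $p$ need not be symmetric. Random weights give
the random average process of Ferrari and Fontes \cite{FF}. The basic nonlinear
example is
\begin{equation}\label{ex}
 \Phi(\eps,\eta)=\eta(0)+\sum_{|j|=1}\chi(\eta(j)-\eta(0))+\eps,
 \qquad \chi\in C^1\hbox{ odd},\quad \delta\le\chi'\le\frac1{2d},
\end{equation}
with any noise of finite variance. Here $A_k=\chi(\nabla_k\eta(0))$.

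Condition (A3) keeps one feature of the linear process: from a translation
invariant initial law, the mean height moves at a speed that does not depend on
that law. Some such condition is needed, since a generic monotone rule is
expected to be in the Kardar--Parisi--Zhang class. Single updates conserve
nothing, and $A$ need not derive from an energy.

\paragraph*{Gaussian limits of interfaces}
Ferrari and Niederhauser \cite{FN} write the linear process as a sum of noises
weighted by a backward random walk. They obtain convergence rates and identify
the limit with the harmonic crystal when the noise is Gaussian. For other noises
they note that little is known about the limit beyond its covariances. In
dimension one, Gaussian space-time fluctuations of linear rules in discrete time
were obtained by Bal\'azs, Rassoul-Agha and Sepp\"al\"ainen \cite{BRS} and by
Sepp\"al\"ainen and Zhai \cite{SZ}. One expects the harmonic crystal and its
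dynamics, the Edwards--Wilkinson equation, to describe nonlinear rules too on
large scales.

This is known for the Langevin dynamics of uniformly convex gradient Gibbs
measures. Funaki and Spohn \cite{FS} proved uniqueness at each slope and the
hydrodynamic limit, Naddaf and Spencer \cite{NS} the free field limit, and
Giacomin, Olla and Spohn \cite{GOS} the equilibrium fluctuations. Armstrong and Wu
\cite{AW} identified the diffusion matrix with the Hessian of the surface
tension; see also Armstrong and Dario \cite{AD}. That dynamics is reversible and
is driven by additive Brownian noise. Cardaliaguet, Dirr and Souganidis
\cite{CDS} proved a hydrodynamic limit without using a Gibbs measure, for a
continuum equation with additive Gaussian noise.

Fluctuations are much less understood out of equilibrium, or when the invariant
measures are not explicit (see the open problems in \cite{CGT}). For nonlinear
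conservative systems, non-equilibrium fluctuations were obtained by Chang and Yau
\cite{CY} in $d=1$, and by Jara and Menezes \cite{JM} and Landim and Sethuraman
\cite{LS} for exclusion processes in $d\le3$. All these models come with explicit
reference measures. None is available for \eqref{ex}.

\paragraph*{Results}
The purpose of this paper is to obtain the Gaussian limit, in and out of
equilibrium, for every rule satisfying (A1)--(A3) and every $d\ge1$.

In Theorem \ref{time} we construct, for each slope $q\in\R^d$, an invariant
measure $\mu_q$ for the process seen from the height at the origin. The
convergence exponents are those found in \cite{FN} for the linear process. Every
translation invariant invariant measure with integrable gradients is a mixture of
the $\mu_q$. Define the effective flux and noise strength
\[
 \bar A(q)=\mu_q(A),\qquad \sigma^2(q)=\iint J(\eps,\eta)^2\,G(d\eps)\,\mu_q(d\eta).
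\]
For additive noise $\sigma^2(q)$ is at least the variance of the noise. We show
that $\bar A$ is $C^1$, Lipschitz and strongly monotone.

Let $u_0:\R^d\to\R$ be Lipschitz and start the process from
\begin{equation}\label{init}
 \eta_0(i)=L\,u_0(i/L).
\end{equation}
Theorem \ref{hydro} says that under diffusive scaling, in a frame moving with
velocity $-b$, the surface converges as $L\to\infty$ to the solution of
\begin{equation}\label{pde}
 \partial_tu=\dv\bar A(\nabla u),\qquad u(0,\cdot)=u_0 .
\end{equation}
Our main result, Theorem \ref{clt}, says that the fluctuation field
\begin{equation}\label{Y}
 Y^L_t(\varphi)=L^{-(d+2)/2}\sum_i\varphi\Bigl(\frac{i+bL^2t}L\Bigr)
 \bigl(\eta_{L^2t}(i)-\E\eta_{L^2t}(i)\bigr)
\end{equation}
converges to the solution of
\begin{equation}\label{spde}
 \partial_tY=\dv\bigl(D\bar A(\nabla u)\nabla Y\bigr)+\sigma(\nabla u)\,\dot W,
 \qquad Y_0=0,
\end{equation}
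where $\dot W$ is space-time white noise. As a consequence each $\mu_q$ scales to
a Gaussian free field (Corollary \ref{gff}). Convergence is in the sense of finite
dimensional distributions. The field is centered at its mean, and we do not claim
that the mean can be replaced by the solution of \eqref{pde} on this scale.

We replace the backward walk of \cite{FN} by the response of the surface to one
extra update. The Clark--Ocone formula writes \eqref{Y} as a sum of increments
weighted by conditional means of responses (Section \ref{s2}). The responses obey
Nash's estimates whatever the surface does (Section \ref{s3}), and they homogenize
(Section \ref{s6}). The Clark--Ocone formula has been used for central limit
theorems for stochastic heat equations, see \cite{CKNP}. The idea of homogenizing
the linearized dynamics comes from \cite{NS,GOS}, and Proposition \ref{dense} is
in the spirit of Varadhan's decomposition of closed forms \cite{V}. Our proof of
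it uses only a relaxation estimate, so that no spectral gap and no knowledge of
$\mu_q$ are required.

\section{Harris graphical construction}\label{s2}

Let $\Pi$ be a Poisson process of points $(t,i,\eps)$, $t\in\R$, $i\in\Z^d$, with
rate 1 at each site and marks of law $G$. Let $\widetilde\Pi$ be its compensated
version. The $\sigma$-algebra $\FF_t$ is generated by the points up to time $t$
and by the initial data, which are always independent of the later points. At each
point we set $\eta_t(i)=\Phi(\eps,\tau_i\eta_{t-})$, and we call the result a
\emph{solution}.

To compute $\eta_t(i)$ from $\eta_s$, follow the paths that run backwards in time
from $(t,i)$ and that may move from $j$ to any site of $j+N$ at the points of
site $j$. The expected number of paths with $n$ moves is at most
$(|N|(t-s))^n/n!$. So the cluster of sites and points they meet is finite, and its
size has all moments. The same holds forwards in time. Hence the solution exists
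for every initial configuration and depends continuously on it. By (A1),
\begin{equation}\label{crude}
 |\eta_t(i)-\eta_s(i)|\le\max_j|\eta_s(j)-\eta_s(i)|+\sum|\Phi(\eps,0)|,
\end{equation}
where the maximum and the sum run over the cluster, which is independent of the
marks. This bound and its analogue for the linear systems below give the
integrability needed for Dynkin's formula. The \emph{drift} of a process is the
time derivative of its compensator.

We write $[f](i)=\sum_{|j|\le C}|f(i+j)|$. The constants $c,C>0$ may change from
line to line and never depend on $L$.

\paragraph*{Linear systems}
An \emph{array} is a predictable family of probability vectors
$(a_j(t,i,\eps))_{j\in N}$ such that $a_j\ge\delta$ for $j\in S$ and good $\eps$,
and such that for all $f:\Z^d\to\R$
\begin{equation}\label{mean}
 \int\sum_ja_jf(i+j)\,dG-f(i)=b\cdot\nabla^cf(i)+\dv(\alpha_tf)(i),
 \qquad |\alpha_tf|\le C[\nabla f],
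\end{equation}
with $\alpha_t$ linear and with constants depending only on the rule. A field $w$
is \emph{driven} by the array, with \emph{source} $e\in L^2(G)$, if at each point
of $\Pi$
\[
 w_t(i)=\sum_ja_j(t,i,\eps)\,w_{t-}(i+j)+e(\eps).
\]
The source is zero unless we say otherwise. The \emph{response} $w^{s,j}$ is the
driven field that equals $\one_{\{j\}}$ at time $s$. It is nonnegative,
$\sum_jw^{s,j}_t\equiv1$, and every driven field satisfies
$w_t=\sum_jw_s(j)\,w^{s,j}_t$.

The \emph{secant array} between two adapted fields $\eta,\eta'$ is
\[
 a_j=\int_0^1\partial_j\Phi\bigl(\eps,\tau_i(\eta+\theta(\eta'-\eta))_{t-}\bigr)\,d\theta ,
 \qquad \partial_j=\partial/\partial\eta(j).
\]
Differentiating (A3) gives \eqref{mean}, with $\alpha$ the same average of the
derivative of $A$. For $\eta'=\eta$ we call it the \emph{tangent array}. We use
two cases.
\begin{itemize}
\item[(a)] If $\eta,\eta'$ are solutions, then $w=\eta'-\eta$ is driven by their
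secant array, and $\alpha w(i)=A(\tau_i\eta')-A(\tau_i\eta)$.
\item[(b)] If $\eta$ is a solution and $l_q(i)=q\cdot i$, then $\eta-l_q$ is driven
by the secant array between $l_q$ and $\eta$, with source $\Phi(\eps,l_q)$. This
source has mean $v+b\cdot q$.
\end{itemize}

\begin{propos}\label{repr}
Let $\eta_0$ be deterministic and let $\gamma:\Z^d\to\R$ have finite support. Then
\begin{equation}\label{co}
 \sum_i\gamma(i)(\eta_t(i)-\E\eta_t(i))=\int_{0<s\le t}J(\eps,\tau_j\eta_{s-})\,
 K(s,j,\eps)\,d\widetilde\Pi(s,j,\eps),
\end{equation}
where $K=\E[\sum_i\gamma(i)w^{s,j}_t(i)\,|\,\FF_{s-}]$. Here the response is taken
for the secant array between $\eta$ and the solution obtained by adding the point
$(s,j,\eps)$ to $\Pi$.
\end{propos}

\begin{proof}
The Clark--Ocone formula for Poisson processes \cite{LP} states that a square
integrable functional satisfies
$F-\E F=\int\E[D_{(s,j,\eps)}F\,|\,\FF_{s-}]\,d\widetilde\Pi$, where $DF$ is the
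change caused by adding the point. The added point changes $\eta_s$ by
$J(\eps,\tau_j\eta_{s-})\one_{\{j\}}$, and this is $\FF_{s-}$-measurable. Now use
(a).
\end{proof}

\section{Energy estimates and variances}\label{s3}

The bounds for driven fields in this section are uniform over arrays. Let $w$ be
driven with source $e$, and replace $w_t$ by $w_t-t\int e\,dG$. Fix $j_1\ne j_2$
in $S$ and put
\begin{gather*}
 I(i)=\sum_ja_jw(i+j)-w(i),\qquad g(i)=w(i+j_1)-w(i+j_2),\\
 V(i)=\int\Bigl[\sum_ja_jw(i+j)^2-\Bigl(\sum_ja_jw(i+j)\Bigr)^2\Bigr]dG .
\end{gather*}
Applying \eqref{mean} to $w^2$ gives the first line below. Expanding the square at
the jumps of the two sites in $g(i)$ gives the second:
\begin{align}
 \drift w(i)^2&=b\cdot\nabla^c(w^2)(i)+\dv\alpha(w^2)(i)-V(i)
 +\int(2eI(i)+e^2)\,dG,\label{e1}\\
 \drift g(i)^2&\ge\tfrac12\int(I(i+j_1)+e)^2dG-3g(i)^2.\label{e2}
\end{align}
For a good mark and $j\in S$, the integrand of $V(i)$ is at least
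$\delta(w(i+j)-w(i)-I(i))^2$. Since $S$ generates $\Z^d$, we get
\begin{equation}\label{e3}
 g^2\le CV,\qquad |\nabla w|^2\le C\Bigl[V+\int I^2dG\Bigr],\qquad
 V+\int I^2dG\le C[\nabla w]^2 .
\end{equation}
The field $g$ is needed because $V$ alone may not control $\nabla w$. For the
nearest neighbor harness, $V$ vanishes on the checkerboard configuration.

\begin{lemma}\label{energy}
For each $n\in\Z$ there are $\kappa,c,C>0$ with the following property. Let
$R\ge1$, $j\in\Z^d$ and $\rho_n(t,i)=(1+|i+bt-j|^2/R^2)^n$. Then
$U=\sum\rho_n(w^2-\kappa g^2)$ lies between $\frac12\sum\rho_nw^2$ and
$\sum\rho_nw^2$, and
\begin{equation}\label{e4}
 \drift U\le-c\sum\rho_n|\nabla w|^2+C|n|R^{-2}\sum\rho_{n-1}w^2
 +C\sum\rho_n\|e\|^2_{L^2(G)},
\end{equation}
provided the sums are integrable. If $w$ is square integrable and is, jointly with
the array, translation invariant in law, then $y=\E(w(0)^2-\kappa g(0)^2)$ is
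comparable to $\E w(0)^2$ and
\begin{equation}\label{e5}
 y'\le-c\,\E|\nabla w(0)|^2+C\|e\|^2_{L^2(G)}.
\end{equation}
\end{lemma}

\begin{proof}
The values of $\rho_n$ at neighboring sites are comparable, uniformly in $R$, and
$|\partial_t\rho_n|\le C\rho_n$. Multiply \eqref{e1} by $\rho_n$ and sum by parts.
The first two terms, together with the time derivative of the weight, give
\[
 \sum(\partial_t\rho_n-b\cdot\nabla^c\rho_n)\,w^2-\sum\nabla\rho_n\cdot\alpha(w^2).
\]
We have
$|\partial_t\rho_n-b\cdot\nabla^c\rho_n|+|\nabla\rho_n|^2/\rho_n\le C|n|R^{-2}\rho_{n-1}$
and $|\alpha(w^2)|\le C[w][\nabla w]$. So for any $\theta>0$ this expression is at
most $\theta\sum\rho_n|\nabla w|^2+C_\theta|n|R^{-2}\sum\rho_{n-1}w^2$. For small
$\kappa$, by \eqref{e2} and $g^2\le CV$, the remaining terms in the drift of $U$
are at most $\sum\rho_n(-cV-c\int I^2dG+C\|e\|^2)$. Use \eqref{e3} and take
$\theta$ small. For \eqref{e5} take expectations instead of sums; the first two
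terms of \eqref{e1} then vanish.
\end{proof}

The next lemma is Nash's argument \cite{N}, carried out in mean square.

\begin{lemma}\label{nash}
Let $w=w^{0,0}$, $n\ge0$ and $\omega_t(i)=(1+|i+bt|^2/(1+t))^n$. For $t\ge0$ and
$T\ge1$, with all expectations conditional on $\FF_0$,
\begin{gather}
 \E\sum w_t=1,\qquad \E\Bigl(\sum w_t\Bigr)^2\le C,\qquad
 \E\sum\omega_tw_t\le C,\label{n1}\\
 \E\sum\omega_tw_t^2\le C(1+t)^{-d/2},\qquad
 \E\int_T^{2T}\sum\omega_t|\nabla w_t|^2dt\le CT^{-d/2}.\label{n2}
\end{gather}
\end{lemma}

\begin{proof}
Let $y_n=\E U$, with $R=1$ and $j=0$. By \eqref{e4}, $y_0'\le-c\,\E\|\nabla w\|_2^2$.
By \eqref{mean} the mass $\|w_t\|_1$ is a martingale. The drift of its square is
$\sum\int I^2dG\le C\|\nabla w\|_2^2$, which has a bounded expected time integral.
This proves the first two claims.

Nash's inequality
$\|w\|_2^2\le C\|\nabla w\|_2^{2d/(d+2)}\|w\|_1^{4/(d+2)}$ and H\"older's
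inequality give $y_0\le C(\E\|\nabla w\|_2^2)^{d/(d+2)}$. So
$y_0'\le-cy_0^{1+2/d}$, and $y_0\le C(1+t)^{-d/2}$. We may assume $n>d/2$. By
\eqref{e4} and H\"older's inequality, $y_n'\le Cy_n^{1-1/n}y_0^{1/n}$. Hence
$y_n\le C(1+t)^{n-d/2}$, and the first bound in \eqref{n2} follows. For the second,
integrate \eqref{e4} with $R^2=T$ over $[T,2T]$. The last bound in \eqref{n1}
follows by Cauchy--Schwarz from \eqref{n2} with exponent $2n+d$.
\end{proof}

\begin{corol}\label{apriori}
Let $\eta_0$ be given by \eqref{init}.

(a) For $R\ge1$, $j\in\Z^d$ and $B_t=\{i:|i+bt-j|\le R\}$,
\[
 \sup_{t\le R^2}\E\sum_{B_t}(\eta_t-vt-\eta_0(j))^2
 +\E\int_0^{R^2}\sum_{B_t}|\nabla\eta_t|^2dt\le CR^{d+2}.
\]

(b) Let $t$ be bounded, let $\varphi$ be supported in a fixed ball, and let $n\ge0$.
Then $Y^L_t(\varphi)=L^{-(d+2)/2}\int JK\,d\widetilde\Pi$ as in \eqref{co}, with
\begin{equation}\label{Kb}
 |K(s,j,\eps)|\le C\|\varphi\|_\infty(1+|j+bs|/L)^{-n},\qquad
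 \E\,Y^L_t(\varphi)^2\le C\|\varphi\|_\infty^2 .
\end{equation}
\end{corol}

\begin{proof}
For (a) apply \eqref{e4} with $n=-d-2$ to $\eta-\eta_0(j)$, which has source
$\Phi(\eps,0)$, and use Gronwall's lemma. The bound on $K$ follows from the last
bound in \eqref{n1}. Since $\int J^2dG\le C(1+[\nabla\eta]^2)$, the variance bound
follows from the isometry for \eqref{co} and from (a).
\end{proof}

\section{Time convergence and invariant measures}\label{s4}

We first show that a driven field with no slope becomes flat.

\begin{lemma}\label{relax}
Let $w$ be a driven field. Suppose that $\nabla w_0$, the array and $\Pi$ are
jointly translation invariant in law, that $\E|\nabla w_0(0)|<\infty$, and that
$(w_0(ne_k)-w_0(0))/n\to0$ in $L^1$ for each $k$. Then
$T^{-1}\int_T^{2T}\E|\nabla w_t(0)|\,dt\to0$ as $T\to\infty$.
\end{lemma}

\begin{proof}
Changing one coordinate at a time, we get $\E|w_0(j)-w_0(0)|=o(|j|)$. We have
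$\nabla w_t=\sum_j(w_0(j)-w_0(0))\nabla w^{0,j}_t$. By translation invariance,
$\E|\nabla w_t(0)|$ is the average of $\E|\nabla w_t(i)|$ over
$|i+bt|\le\sqrt{dT}$. Condition on $\FF_0$, and use Cauchy--Schwarz and \eqref{n2}
for each $w^{0,j}$. The quantity in the statement is then at most
\[
 CT^{-(d+1)/2}\sum_j(1+|j|^2/T)^{-n/2}\,\E|w_0(j)-w_0(0)|,
\]
which tends to zero if $n=d+2$.
\end{proof}

Let $\eta^q_{[s,t]}$ be the solution started at time $s$ from the plane
$l_q+(v+b\cdot q)s$. By (A3) its mean is $l_q+(v+b\cdot q)t$.

\begin{thm}\label{time}
The following hold for every $q\in\R^d$.

{\bf Stationarity} There is a solution $(\eta^q_t,\,t\in\R)$, defined modulo
constants, which is an adapted function of $\Pi$ commuting with space and time
translations. Its gradient is square integrable and has mean $q$. We call $\mu_q$
the law of $\eta^q_t$.

{\bf $L^2$ time convergence} For $T\ge1$,
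\begin{equation}\label{r1}
 \frac1T\int_T^{2T}\E|\nabla\eta^q_{[t-r,t]}(0)-\nabla\eta^q_t(0)|^2\,dr
 \le C_qT^{-d/2}.
\end{equation}
If $d\ge3$, the constants can be chosen so that
\begin{equation}\label{r2}
 \E\bigl(\eta^q_{[t-T,t]}(0)-\eta^q_t(0)\bigr)^2\le C_qT^{1-d/2}.
\end{equation}

{\bf Uniqueness} Let $\nu$ be a translation invariant law on configurations modulo
constants, with integrable gradient. If $\nu$ is invariant for the process, then
it is a mixture of the measures $\mu_q$.
\end{thm}

\begin{proof}
{\bf $L^2$ time convergence.} Constants may depend on $q$. Applying \eqref{e5} to
$\eta^q_{[0,t]}-l_q$ gives $\int_0^t\E|\nabla\eta^q_{[0,s]}(0)|^2ds\le Ct$. We use
\eqref{co}, Jensen's inequality and translation invariance, and then Young's
convolution inequality and \eqref{n1}:
\begin{equation}\label{spec}
 \Var\sum_i\gamma(i)\eta^q_{[0,t]}(i)
 \le\int_0^t\!\!\int\E\Bigl[J^2\sum_j\Bigl(\sum_i\gamma(i+j)w^{s,0}_t(i)\Bigr)^2\Bigr]dG\,ds
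 \le Ct\,\|\gamma\|_2^2 .
\end{equation}
Let $0\le h\le3T$ and $w_t=\eta^q_{[-h,t]}-\eta^q_{[0,t]}$. This field is centered
and translation invariant. Compare $w_t(0)$ with its average over a cube of side
$R$. By \eqref{spec}, for $t\le T$ and all integers $R\ge1$,
\[
 \E w_t(0)^2\le CT,\qquad \E w_t(0)^2\le CR^2\,\E|\nabla w_t(0)|^2+CTR^{-d}.
\]
Optimizing in $R$, we see that \eqref{e5} gives $y'\le-cT^{-2/d}y^{1+2/d}$ on
$[0,T]$. Thus $y(T)\le CT^{1-d/2}$, and by \eqref{e5} again
\begin{equation}\label{cauchy}
 \sup_{t\ge T}\E w_t(0)^2+\int_T^\infty\E|\nabla w_t(0)|^2dt\le CT^{1-d/2}.
\end{equation}
For $d\ge3$, a time shift and a sum over dyadic scales give \eqref{r2}. For any
$d$ put $X_r=\nabla\eta^q_{[-r,0]}(0)$. Integrating \eqref{cauchy} over $h$ gives,
for $T\le T'\le2T$,
\[
 \frac1{TT'}\int_T^{2T}\!\!\int_{T'}^{2T'}\E|X_r-X_{r'}|^2\,dr'\,dr\le CT^{-d/2}.
\]
Summing over dyadic scales, we find that the averages $T^{-1}\int_T^{2T}X_r\,dr$
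converge in $L^2$ and that the limit satisfies \eqref{r1}. The translates of this
limit define $\nabla\eta^q_t(i)$.

{\bf Stationarity.} Fix $s<t$ and take $r$ uniform in $[T,2T]$. By \eqref{r1}, the
gradients of $\eta^q_{[-r,s]}$ and $\eta^q_{[-r,t]}$ converge in probability as
$T\to\infty$. The evolution from $s$ to $t$ is continuous, so the limit is a
solution. The other properties hold by construction. As a factor of independent
variables, $\mu_q$ is ergodic under each nonzero translation.

{\bf Uniqueness.} Let $\eta_0$ have law $\nu$ and be independent of $\Pi$. By the
ergodic theorem $(\eta_0(ne_k)-\eta_0(0))/n$ converges, almost surely and in $L^1$,
to a limit $Q_k$. A translation changes the numerator by two integrable terms
whose laws do not depend on $n$, so $Q$ is invariant under all translations.
Conditionally on $Q=q$, Lemma \ref{relax} applies to $\eta-\eta^q$. Hence, for
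bounded Lipschitz local $f$,
$\nu(f)=\lim T^{-1}\int_T^{2T}\E f(\eta_t)\,dt=\E\,\mu_Q(f)$.
\end{proof}

An ergodic height field with mean zero is determined by its gradients, by the
ergodic theorem. So for $d\ge3$ and $v=0$ the law of $\eta^0_t$ is the only
ergodic invariant law of the heights with mean zero. For linear rules this was
conjectured in \cite{FN}; Hsiao \cite{Hs} proved it under a variance assumption.

\section{Hydrodynamic limit}\label{s5}

From now on $\eta$ is the solution started from \eqref{init}. For a lattice field
$f_t(i)$ write
\[
 f^L(t,x)=f_{L^2t}(\lfloor Lx-bL^2t\rfloor).
\]
For a local function $h$, we denote by $h^L$ this rescaling of $h(\tau_i\eta_t)$.
Put $u_L=L^{-1}(\eta_t-vt)^L$. Double integrals are with respect to $dt\,dx$.
Solutions of \eqref{pde} are weak solutions such that the norms of $u$ and
$\nabla u$ in $L^2([0,T]\times\{|x|\le R\})$ grow at most polynomially in $R$.

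\begin{thm}\label{hydro}
The following hold.

{\bf Ellipticity} $\bar A$ is Lipschitz, and for all $q,q'$
\begin{equation}\label{ell}
 (q'-q)\cdot(\bar A(q')-\bar A(q))\ge c|q'-q|^2,\qquad
 \E|\nabla\eta^{q'}_0(0)-\nabla\eta^q_0(0)|^2\le C|q'-q|^2 .
\end{equation}

{\bf Convergence} Equation \eqref{pde} has a unique solution $u$, and
$\E\iint_B|u_L-u|^2\to0$ for every bounded $B\subset[0,\infty)\times\R^d$.

{\bf Local equilibrium} For Lipschitz local $h$ and
$\psi\in C_c([0,\infty)\times\R^d)$,
\begin{equation}\label{le1}
 \iint\psi\,(h^L)^2\to\iint\psi\,\mu_{\nabla u}(h^2)\quad\hbox{in }L^1(\PP).
\end{equation}
For bounded continuous local $h$ and integrable $\psi$,
\begin{equation}\label{le2}
 \E\iint\psi\,h^L\to\iint\psi\,\mu_{\nabla u}(h).
\end{equation}
\end{thm}

\begin{proof}
{\bf Compactness.} By Corollary \ref{apriori}(a), $u_L$ and $(\nabla\eta)^L$ are
locally bounded in $L^2(\PP\times dt\,dx)$, with polynomial growth. For
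$\varphi\in C_c^\infty(\R^d)$, (A3) and summation by parts give
\[
 \E\int\varphi\,u_L(t)\,dx=\int\varphi\,u_0\,dx
 -\int_0^t\!\!\int\nabla\varphi\cdot\E A^L\,dx\,ds+O(1/L).
\]
The right side is equicontinuous in $t$, up to the error term. By \eqref{Kb} the
variance of $\int\varphi\,u_L(t)\,dx$ tends to zero. By the gradient bound,
mollifying $u_L$ in space on scale $\theta$ changes it by $O(\theta+1/L)$ in
local $L^2$ norm. So along a subsequence $u_L$ converges, locally in
$L^2(\PP\times dt\,dx)$, to a deterministic $u$. We may also assume that $\E A^L$
converges weakly to some $F$. Then $\partial_tu=\dv F$ and $u(0)=u_0$. If
$u_0(x)=q\cdot x$, then $u=q\cdot x$, and $F=\bar A(q)$ by \eqref{r1}.

{\bf Comparison with planes.} Let $w_t=\eta_t-\eta^q_{[0,t]}$. Take $\psi\ge0$ in
$C_c^\infty((0,\infty)\times\R^d)$ and put
\begin{equation}\label{rho}
 \rho(t,i)=\psi\bigl(t/L^2,(i+bt)/L\bigr).
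\end{equation}
By \eqref{e1},
\[
 \E\int\sum\rho V\,dt=\E\int\sum\bigl((\partial_t\rho-b\cdot\nabla^c\rho)\,w^2
 -\nabla\rho\cdot\alpha(w^2)\bigr)dt .
\]
Here $\partial_t\rho-b\cdot\nabla^c\rho=L^{-2}\partial_t\psi+O(L^{-3})$ and
$\alpha(w^2)=2w\,\alpha w+O([\nabla w]^2)$. Moreover $w^L/L$ converges strongly to
$z=u-q\cdot x$, while $(\alpha w)^L$ is bounded in $L^2$ and its mean converges
weakly to $F-\bar A(q)$. So after division by $L^{d+2}$ the right side tends to
\[
 \iint\bigl(z^2\partial_t\psi-2z\,\nabla\psi\cdot(F-\bar A(q))\bigr)
 =2\iint\psi\,(\nabla u-q)\cdot(F-\bar A(q)),
\]
where we used $\partial_tz=\dv(F-\bar A(q))$. Since $\partial_t\rho$ and
$\nabla\rho$ are $O(1/L)$, \eqref{e2} and \eqref{e3} give
$\E\int\sum\rho|\nabla w|^2dt\le C\,\E\int\sum\rho V\,dt+O(L^{d+1})$. By
\eqref{r1} we may replace $\eta^q_{[0,t]}$ by $\eta^q_t$ on the left. We obtain
\begin{equation}\label{comp}
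 \limsup_L\E\iint\psi\,|(\nabla\eta-\nabla\eta^q)^L|^2
 \le C\iint\psi\,(\nabla u-q)\cdot(F-\bar A(q)).
\end{equation}

{\bf Ellipticity.} Let $\Delta^2=\E|\nabla\eta^{q'}_0(0)-\nabla\eta^q_0(0)|^2$.
For $u_0=q'\cdot x$, \eqref{comp} and \eqref{r1} give
$\Delta^2\le C(q'-q)\cdot(\bar A(q')-\bar A(q))$. Also $\Delta\ge|q'-q|$ and
$|\bar A(q')-\bar A(q)|\le C\Delta$. The claims follow.

{\bf Convergence.} We use Minty's argument \cite{M}. By \eqref{comp} and the
continuity of $\bar A$, at almost every point we have
$(\nabla u-q)\cdot(F-\bar A(q))\ge0$ for all $q$. Letting $q\to\nabla u$ from every
direction gives $F=\bar A(\nabla u)$. So $u$ solves \eqref{pde}. If $z$ is the
difference of two solutions, then \eqref{ell} and the Lipschitz property give
$y'\le Cy$ for $y=\int(1+|x|^2)^{-n}z^2dx$ with $n$ large. Hence $z=0$ and the
whole sequence converges.

{\bf Local equilibrium.} The right side of \eqref{comp} is now at most
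$C\iint\psi|\nabla u-q|^2$. Given $\psi$ as above and $\theta>0$, use a fine
partition of unity to write $\psi=\sum_m\psi_m$, a finite sum, and choose $q_m$ with
$\sum_m\iint\psi_m|\nabla u-q_m|^2\le\theta^2$. In the term with $\psi_m$, replace
$\eta$ by $\eta^{q_m}$ on the left of \eqref{le1}, and $\mu_{\nabla u}$ by
$\mu_{q_m}$ on the right. By Cauchy--Schwarz, \eqref{comp} and \eqref{ell}, the
total error in $L^1(\PP)$ is at most $C\theta$ in the limit. After these
replacements \eqref{le1} is the ergodic theorem for $\mu_{q_m}$. A general $\psi$ is
handled by approximation, since by Corollary \ref{apriori}(a) with
$R^2=\theta L^2$ the strip $t\le\theta$ contributes $O(\theta)$.

A bounded Lipschitz function is a constant plus the square of a Lipschitz
function. So \eqref{le2} follows by approximation, as $(\nabla\eta)^L$ is locally
bounded in $L^2$.
\end{proof}

\section{Linear response}\label{s6}

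A \emph{form} is a finite sum
\[
 \ell(\eta)[w]=\sum_zf_z(\eta)\cdot\nabla w(z),
\]
where the $f_z$ are bounded continuous local functions with values in $\R^d$. The
\emph{reduction} of this representation is $f=\sum_zf_z\circ\tau_{-z}$. A form can
have several representations, and hence several reductions. If $(\nabla\eta,\nabla w)$
is translation invariant and $\nabla w$ is integrable, then
$\E\,\ell(\eta)[w]=\E[f(\eta)\cdot\nabla w(0)]$. The derivative $A_k'(\eta)[w]$ is a
form. So is
\[
 \LL\ell(\eta)[w]=\sum_i\int\bigl(\ell(\eta^{i,\eps})[w^{i,\eps}]-\ell(\eta)[w]\bigr)G(d\eps),
\]
where $w^{i,\eps}$ is $w$ with $w(i)$ replaced by
$\sum_j\partial_j\Phi(\eps,\tau_i\eta)w(i+j)$. It is the drift of $\ell$ when $w$ is
driven by the tangent array. Let $\NN$ be the linear space of all reductions of
all forms $\LL\ell$.

\begin{propos}\label{dense}
For each $q$, the space $\NN+\R^d$ is dense in $L^2(\mu_q;\R^d)$.
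\end{propos}

\begin{proof}
Let $\xi$ be orthogonal to $\NN$ and to the constants. The zero form is $\LL0$, and
it can be represented as any bounded continuous local function times the
circulation of $\nabla w$ around a plaquette. Orthogonality to the reductions of
these representations shows that $\xi(\tau_i\eta^q_0)$ has no circulation. So it
equals $\nabla w_0(i)$ for some field $w_0$. Drive $w$ by the tangent array of
$\eta^q$. By the analogue of \eqref{crude}, $\E|\nabla w_t(0)|$ is locally bounded
in $t$.

Fix a form $\ell$ and put $H(t)=\E\,\ell(\eta^q_t)[w_t]$. Then
$H^{(n)}(t)=\E\,\LL^n\ell(\eta^q_t)[w_t]$. For $n\ge1$ this vanishes at $t=0$,
because $\xi\perp\NN$.

We claim that $H$ is analytic. Write $\ell=\sum_jc_j(\eta)w(j)$ and call
$\sup_\eta\sum_j|c_j|$ its norm. Let $B$ be the set of sites at which $\ell$ reads
$\eta$ or $w$. Then $\LL\ell$ is a sum of $2|B|$ forms of no larger norm, each
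reading at most $|N|$ new sites. So $\LL^n\ell$ is a sum of at most
$\prod_{m<n}2(|B|+m|N|)$ such forms, and
\[
 |\LL^n\ell(\eta)[w]|\le C_\ell\,(3|N|)^n\,n!\sum_{|z|\le C_\ell n}|\nabla w(z)|.
\]
This proves the claim. Hence $H$ is constant.

For $\ell=f\cdot\nabla w(0)$ we get
$|\mu_q(f\cdot\xi)|\le\|f\|_\infty\E|\nabla w_t(0)|$ for all $t$. Since
$\mu_q(\xi)=0$, the ergodic theorem shows that Lemma \ref{relax} applies to $w$.
So $\mu_q(f\cdot\xi)=0$ for all bounded continuous local $f$, and $\xi=0$.
\end{proof}

\begin{corol}\label{decomp}
$\bar A$ is $C^1$. Let $f_k$ be a reduction of $A'_k$. For every $q$ and $\theta>0$
there are a neighborhood $O$ of $q$, a vector $\beta\in\R^d$ and a bounded
continuous local $r$ such that $f_k-\beta-r\in\NN$ and
\[
 \mu_{q'}(|r|^2)\le\theta^2,\qquad|\nabla\bar A_k(q')-\beta|\le C\theta
 \qquad\hbox{for all }q'\in O .
\]
The constant $C$ depends only on the rule.
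\end{corol}

\begin{proof}
Proposition \ref{dense} gives $\beta$ and $r$ with $\mu_q(|r|^2)<\theta^2$. By
\eqref{ell} this inequality persists in a neighborhood $O$ of $q$. Fix $q'\in O$ and
put $w=(\eta^{q'+h}-\eta^{q'})/|h|$. Its gradient is stationary, has mean $h/|h|$,
and is bounded in $L^2$ by \eqref{ell}. By stationarity the drift of any
$\ell(\eta^{q'})[w]$ has mean zero.

As $h\to0$, the secant coefficients of $\Phi$ and of $A$ converge boundedly and in
probability to the tangent ones. Hence $\E\,\LL\ell(\eta^{q'})[w]\to0$, and
\[
 \bar A_k(q'+h)-\bar A_k(q')=|h|\,\E[f_k\cdot\nabla w(0)]+o(|h|)
 =\beta\cdot h+|h|\,\E[r\cdot\nabla w(0)]+o(|h|).
\]
The middle term on the right is at most $C\theta|h|$ in absolute value. Taking
$q'=q$ and $\theta\to0$, we see that the vectors $\beta$ converge and that
$\bar A_k$ is differentiable at $q$. Since $q$ is arbitrary, the display then gives
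$|\nabla\bar A_k(q')-\beta|\le C\theta$ on $O$. This implies that $\nabla\bar A_k$
is continuous.
\end{proof}

The matrix $\ba(t,x)=D\bar A(\nabla u(t,x))$ is bounded and, by \eqref{ell},
uniformly elliptic. For $\varphi\in C_c^\infty(\R^d)$ let $\varphi_{s,t}$ be the
finite energy solution of
\begin{equation}\label{back}
 \partial_s\varphi_{s,t}+\dv(\ba^{\mathsf T}\nabla\varphi_{s,t})=0\quad(s<t),
 \qquad\varphi_{t,t}=\varphi .
\end{equation}
It is bounded and continuous in $(s,x)$, by the maximum principle and the De
Giorgi--Nash theorem \cite[Chapter III]{LSU}.

\begin{propos}\label{response}
Suppose $s_L/L^2\to s\in(0,t)$ and $(j_L+bs_L)/L\to x$. Let $\eta'$ be the solution
that equals $\eta+\lambda_L\one_{\{j_L\}}$ at time $s_L$, where the $\lambda_L$ are
$\FF_{s_L}$-measurable and uniformly bounded. Let $w=w^{s_L,j_L}$ be the response
for the secant array between $\eta$ and $\eta'$. Then
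\[
 K_L:=\E\Bigl[\sum_i\varphi\Bigl(\frac{i+bL^2t}L\Bigr)w_{L^2t}(i)\Bigm|\FF_{s_L}\Bigr]
 \to\varphi_{s,t}(x)\quad\hbox{in }L^1(\PP).
\]
\end{propos}

\begin{proof}
Let $\xi_L$ be the sign of $K_L-\varphi_{s,t}(x)$. It is $\FF_{s_L}$-measurable, so
multiplying by it preserves martingales after time $s_L$. Fix $s'\in(s,t)$ and work
on $(s',t)\times\R^d$. By \eqref{n2}, the fields $L^dw^L$ and $L^{d+1}(\nabla w)^L$
are bounded in $L^2(\PP\times dt\,dx)$, by a constant $C_{s'}$. Along a subsequence
$\E\xi_L\to m$, and for every $s'$ we have weak limits in $L^2$
\[
 L^d\E[\xi_Lw^L]\rightharpoonup W,\qquad
 L^{d+1}\E[\xi_L(\nabla w)^L]\rightharpoonup\nabla W,\qquad
 L^{d+1}\E[\xi_L(\alpha w)^L]\rightharpoonup F .
\]
As in the proof of Theorem \ref{hydro}, \eqref{mean} gives $\partial_tW=\dv F$. It
also gives equicontinuity in time, so the first limit holds at each time in
$(s,t]$.

{\bf Identification of the flux.} For a form $\ell$, let $\langle\ell\rangle_L$ be
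$L^{d+1}$ times the rescaling of $\E[\xi_L\,\ell(\tau_i\eta)[\tau_iw]]$. These
functions are bounded in $L^2$. So their weak limits can be tested against smooth
compactly supported $\psi$, or equivalently against the lattice weights
\eqref{rho}. We make three observations.

First, if $f$ is a reduction of $\ell$, then
$\langle\ell-f\cdot\nabla w(0)\rangle_L\rightharpoonup0$. Indeed a bounded lattice
shift changes $\rho$ by $O(1/L)$.

Second, $(\eta'-\eta)^L=\lambda_Lw^L$ tends to zero in measure, and $(\nabla\eta)^L$
is locally bounded in $L^2$. As $\Phi(\eps,\cdot)$ and $A$ are $C^1$, the
differences between secant and tangent coefficients tend to zero boundedly and
locally in measure for $\PP\times G\times dt\,dx$. By Cauchy--Schwarz they do not
affect weak limits. In particular $\langle A_k'\rangle_L\rightharpoonup F_k$.

Third, $\langle\LL\ell\rangle_L\rightharpoonup0$. To see this, write
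$\ell_i=\ell(\tau_i\eta)[\tau_iw]$. Dynkin's formula gives
\[
 L^{-1}\E\Bigl[\xi_L\int\sum_i\rho\,\drift\ell_i\,dt\Bigr]
 =-L^{-1}\E\Bigl[\xi_L\int\sum_i\partial_t\rho\;\ell_i\,dt\Bigr].
\]
The right side is $O(1/L)$, because $\partial_t\rho=O(1/L)$. By the second
observation the left side is $\iint\psi\langle\LL\ell\rangle_L+o(1)$.

Now fix $k$ and $\theta$. Cover $\R^d$ by countably many sets $O_n$ from Corollary
\ref{decomp}, with data $\beta_n,r_n$. Partition space-time into measurable sets
$E_n\subset\{\nabla u\in O_n\}$. By the three observations,
$\langle r_n\cdot\nabla w(0)\rangle_L\rightharpoonup F_k-\beta_n\cdot\nabla W$. Let
$\psi\in L^2$ be supported in finitely many $E_n$. Cauchy--Schwarz and \eqref{le2}
give
\[
 \Bigl|\sum_n\iint_{E_n}\psi\,(F_k-\beta_n\cdot\nabla W)\Bigr|
 \le C_{s'}\Bigl(\sum_n\iint_{E_n}\psi^2\mu_{\nabla u}(|r_n|^2)\Bigr)^{1/2}
 \le C_{s'}\theta\|\psi\|_2 .
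\]
On $E_n$ we have $|\beta_n-\nabla\bar A_k(\nabla u)|\le C\theta$. Letting
$\theta\to0$ we obtain $F=\ba\nabla W$.

{\bf Conclusion.} Thus $W$ is a finite energy solution of
$\partial_tW=\dv(\ba\nabla W)$ on each $(s',t)$. By \eqref{back}, the integral
$\int\varphi_{s',t}\,W(s')\,dy$ does not depend on $s'\in(s,t]$. By \eqref{n1},
\[
 \int W(s',y)\,dy=m,\qquad\int|W(s',y)|\Bigl(1+\frac{|y-x|^2}{s'-s}\Bigr)dy\le C .
\]
Letting $s'\downarrow s$ gives $\int\varphi\,W(t)\,dy=m\,\varphi_{s,t}(x)$. This
says that $\E[\xi_L(K_L-\varphi_{s,t}(x))]\to0$. The argument applies to every
subsequence, so the proposition follows.
\end{proof}

\section{Gaussian fluctuations}\label{s7}

\begin{thm}\label{clt}
Assume (A1)--(A3). Let $d\ge1$ and let $u_0$ be Lipschitz. The finite dimensional
distributions of $(Y^L_t(\varphi):t\ge0,\ \varphi\in C_c^\infty(\R^d))$ converge to
those of the solution of \eqref{spde}, that is, of the centered Gaussian field with
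\[
 \E\,Y_t(\varphi)Y_{t'}(\varphi')=\int_0^{t\wedge t'}\!\!\int
 \sigma^2(\nabla u(s,x))\,\varphi_{s,t}(x)\,\varphi'_{s,t'}(x)\,dx\,ds .
\]
\end{thm}

\begin{proof}
It suffices to treat a finite sum $\sum_nY^L_{t_n}(\varphi^n)$. By Corollary
\ref{apriori}(b) it is the terminal value of a martingale
$L^{-(d+2)/2}\int JK\,d\widetilde\Pi$, where $K$ is the sum of the kernels of the
terms and obeys \eqref{Kb}. The predictable quadratic variation up to time $L^2t$
is
\begin{equation}\label{qv}
 \int_0^t\!\!\iint(J^L)^2(K^L)^2\,dG\,dx\,ds .
\end{equation}
Put $f(s,x)=\sum_n\varphi^n_{s,t_n}(x)\one_{\{s<t_n\}}$. Apply Proposition
\ref{response} with $\lambda_L=J\one_{\{|J|\le M\}}$, for each fixed $(s,x,\eps)$.
It shows that for every $M$,
\begin{equation}\label{kf}
 (K^L-f)\one_{\{|J^L|\le M\}}\to0\quad
 \hbox{locally in measure for }\PP\times G\times ds\,dx .
\end{equation}
The local function $h_M=(\int(|J|-M/2)_+^2\,dG)^{1/2}$ is Lipschitz, and
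$\int J^2\one_{\{|J|>M\}}dG\le4h_M^2$. So \eqref{le1} and dominated convergence
give, for bounded $B$,
\begin{equation}\label{ui}
 \lim_{M\to\infty}\limsup_{L\to\infty}
 \E\iint_B\int(J^L)^2\one_{\{|J^L|>M\}}\,dG=0 .
\end{equation}
In particular $K^L\to f$ locally in measure, and $f$ inherits the decay in
\eqref{Kb}.

By this decay and Corollary \ref{apriori}(a), large $|x|$ contribute uniformly
little to \eqref{qv}. By \eqref{kf} and \eqref{ui} we may replace $K^L$ by $f$ on
bounded sets. The function $f$ is bounded, and continuous except at the times
$t_n$. So \eqref{le1}, with $h=(\int J^2dG)^{1/2}$, shows that \eqref{qv} converges
in probability to $\int_0^t\int\sigma^2(\nabla u)f^2\,dx\,ds$.

The jumps of the martingale are at most $CL^{-(d+2)/2}|J|$. So \eqref{ui} and the
same bound for large $|x|$ give the Lindeberg condition. Square integrable
martingales that satisfy this condition, and whose predictable quadratic variations
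converge in probability to a continuous deterministic function, converge in law to
the Gaussian martingale with that variance \cite[Section VIII.3]{JS}.
\end{proof}

\paragraph*{The stationary process}
Fix $q$ and let $D$ be the symmetric part of $D\bar A(q)$. Let $Y^q$ be the centered
Gaussian field with
\[
 \E\,Y^q_t(\varphi)Y^q_{t'}(\varphi')=\sigma^2(q)\int
 \hat\varphi(k)\,\overline{\hat\varphi'(k)}\;
 \frac{e^{-|t-t'|\,k\cdot Dk}}{2\,k\cdot Dk}\,\frac{dk}{(2\pi)^d}.
\]
In $d\le2$ the test functions must have integral zero. This is the stationary
solution of the Edwards--Wilkinson equation
$\partial_tY=\dv(D\nabla Y)+\sigma(q)\dot W$. At each time it is a Gaussian free
field.

\begin{corol}\label{gff}
For $d\ge1$ and $f\in C_c^\infty(\R^d;\R^d)$, in finite dimensional distributions,
\[
 L^{-d/2}\sum_if\Bigl(\frac{i+bL^2t}L\Bigr)\cdot\bigl(\nabla\eta^q_{L^2t}(i)-q\bigr)
 \;\Longrightarrow\;Y^q_t(-\dv f).
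\]
For $d\ge3$, the field \eqref{Y} formed with $\eta^q$ converges in the same sense to
$Y^q$.
\end{corol}

\begin{proof}
Replace $\eta^q_{L^2t}$ by $\eta^q_{[-rL^2,L^2t]}$, with $r$ large. Sum by parts,
shift time by $rL^2$, and shift space by $\lfloor brL^2\rfloor$. The sum becomes
$Y^L_{t+r}(\varphi_L)$ for the profile $u_0=q\cdot x$, where $\varphi_L\to-\dv f$
uniformly. By \eqref{Kb} and Theorem \ref{clt} it has a Gaussian limit, with
$\ba=D\bar A(q)$ constant. By Fourier transform, the covariances of this limit tend
to those in the statement as $r\to\infty$.

It remains to bound the error of the replacement. By \eqref{r1} its second moment,
averaged over $r\in[T,2T]$, is at most $CL^d(TL^2)^{-d/2}=CT^{-d/2}$. The same holds
for any finite sum of such errors. By Fatou's lemma, along any sequence of $L$ there
is an $r\in[T,2T]$ for which the lower limit of this second moment is at most
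$CT^{-d/2}$. Letting $T\to\infty$ identifies every limit point of the
characteristic functions. For the heights in $d\ge3$, \eqref{r2} bounds the second
moment of the error by $CL^{d-2}(rL^2)^{1-d/2}=Cr^{1-d/2}$, and we conclude in the
same way.
\end{proof}

\end{document}
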